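# One plane wave determines a sound-hard obstacle at almost every wave number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the recovery of a sound-hard obstacle in $\mathbb R^3$ from the far-field pattern of a single plane wave. Fix any obstacle of class $C^2$ and any incident direction. We prove that, for every wave number outside a set of logarithmic capacity zero, no other obstacle of class $C^2$ has the same far-field pattern. Nothing is assumed about size, convexity, trapping or the number of components. The main step shows that, apart from countably many wave numbers, a surface on which the total field satisfies the Neumann condition at one wave number carries that condition at all of them. It rests on a Phragmén–Lindelöf argument in the complexified distance to the obstacle.

## 1 Introduction

An obstacle placed in a time-harmonic plane wave produces a scattered wave, whose angular profile at infinity is the far-field pattern. In three dimensions this pattern and the unknown boundary both depend on two variables, so one may hope that one incident wave identifies the obstacle. This is Schiffer's problem [CK19, Chapter 5]. For sound-soft obstacles, Schiffer proved uniqueness from infinitely many waves [LP67]. Colton and Sleeman reduced their number to a finite one under a bound on the size [CS83]. Both arguments use the discreteness of the Dirichlet spectrum of a region lying between two competing obstacles.

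For sound-hard obstacles that argument is unavailable. The intervening region can have cusps even when both boundaries are smooth, and its Neumann spectrum need not be discrete. Kirsch and Kress [KK93], following Isakov [Isa90], obtained uniqueness from all incident directions by means of singular solutions. Results with few waves have required geometric hypotheses. Liu and Zou [LZ06] treated polyhedral scatterers, and Elschner and Yamamoto [EY08] showed that one wave determines a solid sound-hard polyhedron. Honda, Nakamura and Sini [HNS13] treated nowhere analytic boundaries. Unconditional single-wave uniqueness was announced in [Liu16, Ram16], but the later literature does not regard the question as settled by these preprints, and we make no use of them.

Two recent constructions show that a prescribed wave can fail. Wu and Yang [WY26] found distinct sound-soft obstacles with analytic boundaries and the same pattern. Diao, Liu and Tao [DLT26] found such pairs with piecewise smooth Lipschitz boundaries, in both the sound-soft and the sound-hard case. In these examples the obstacles are designed for the wave. It is therefore natural to fix the obstacle first and ask whether a typical wave determines it.

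H. Liu [Liu24] proposed this point of view. He observed that almost every wave distinguishes two given sound-soft obstacles. For two given sound-hard obstacles he obtained only that equal data almost surely force them to meet.

Here we prove generic single-wave uniqueness for sound-hard obstacles in $\mathbb R^3$. The exceptional set of wave numbers depends only on the true obstacle and the incident direction. The competitor is arbitrary and may change with the wave number. Since there are uncountably many competitors, a statement about each fixed pair would not give this conclusion.

### 1.1 Framework and main results

An *obstacle* is a nonempty bounded open set $D\subset\mathbb R^3$ of class $C^2$ whose exterior $\Omega=\mathbb R^3\setminus\overline D$ is connected. Let $\nu$ be the unit normal pointing into $\Omega$, and fix a unit vector $d$. For $k>0$, the total field $u(x,k)=e^{ikx\cdot d}+u^s(x,k)$ is the solution of

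$$
(\Delta+k^2)u=0\ \text{ in }\Omega,\qquad \partial_\nu u=0\ \text{ on }\partial D,
$$

for which $u^s$ satisfies the Sommerfeld radiation condition. It belongs to $C^1(\overline\Omega)$. The far-field pattern $u^\infty_D$ is defined by

$$
u^s(r\theta,k)=\frac{e^{ikr}}{r}\big(u^\infty_D(\theta,k)+O(r^{-1})\big),\qquad \theta\in S^2 .
$$

If two obstacles have the same pattern at $k$, then by Rellich's lemma their total fields agree in the unbounded component of the intersection of their exteriors. See [CK83, CK19] for these facts.

**Theorem 1.1.** *For every obstacle $D$ and direction $d$ there is a countable set $E\subset(0,\infty)$ with the following property. If $k\in(0,\infty)\setminus E$ and $D'$ is an obstacle with $u^\infty_{D'}(\cdot,k)=u^\infty_D(\cdot,k)$, then $D'\subset D$.*

A competitor contained in $D$ can be detected only by continuing the field into $D$. This enlarges the exceptional set and gives our main result.

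**Theorem 1.2.** *For every obstacle $D$ and direction $d$ there is a polar set $\widetilde E\subset(0,\infty)$ with the following property. If $k\in(0,\infty)\setminus\widetilde E$ and $D'$ is an obstacle with $u^\infty_{D'}(\cdot,k)=u^\infty_D(\cdot,k)$, then $D'=D$.*

Polar means of logarithmic capacity zero in $\mathbb C$. Such a set has Hausdorff dimension zero, and in particular Lebesgue measure zero on the line. The theorems do not decide whether a particular $k$ is exceptional. They are stated in three dimensions, and the proof does not cover the plane, where the field has a logarithmic branch point at $k=0$.

### 1.2 Analytic continuation in the wave number and the distance

Suppose that the normal derivative of $u(\cdot,k)$ vanishes on a surface, with $k$ real. Then both

$$
\nabla u(\cdot,k)\qquad\text{and}\qquad \nabla u(\cdot,-k)=\overline{\nabla u(\cdot,k)}
$$

are tangent to it. This overdetermination is noted in [DLT26, Section 1.3], and its Dirichlet analogue was exploited by Gintides [Gin05]. Written with $-k$, the condition is holomorphic. Hence a surface that moves with $k$ generates a complex hypersurface in the variables $(x,k)$. By a theorem of Hartogs, such a hypersurface extends to points $x$ far from the obstacle, where the corresponding values of $k$ may be large and complex.

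We examine it at a large complex distance $t$ in the backscattering direction. The explicit resolvent kernel gives

$$
u=e^{-ikt}+e^{ikt}a,
$$

with $a$ holomorphic at $t=\infty$. This is a form of the Atkinson–Wilcox expansion [Wil56]. The technique of complexifying a distance in a resolvent kernel, removing the explicit exponential and estimating the remainder in a sector is used for magnetic tunneling in [FKSW26].

Where the incident wave dominates, we show that a surface tangent to both gradients is a plane parallel to $d$. Every other surface is confined to a region in which $e^{-k^2t}$ is bounded for $t$ in a half-plane and decays faster than every exponential for real $t$. The Phragmén–Lindelöf principle then rules out moving surfaces. Planes parallel to $d$ are treated separately, by reflection.

### Outline

Section 2 begins with Theorem 2.1, which states that Neumann surfaces persist at all wave numbers. Sections 2.1 and 2.2 study the field and its invariant surfaces at complex distance. Section 2.3 proves Theorem 2.1 away from planes parallel to $d$, and Section 2.4 treats those planes. Theorem 1.1 follows in Section 2.5. Section 3 derives Theorem 1.2 from an orthogonality relation. Appendix A contains the required facts about continuation of the total field.

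## 2 Proof of Theorem 1.1

By Proposition A.1, $u$ is meromorphic in $k\in\mathbb C$, with poles only in $\operatorname{Im}k<0$. Choose an entire function $\chi$, vanishing only at these poles, such that $U=\chi u$ is entire in $k$.

A *family* on an open set $B\subset\mathbb R^3$ is a continuous function on $B\times\mathbb C$ that is entire in $k$ and solves the Helmholtz equation in $x$ for each $k$. Continue the family $U$ along all paths in $\mathbb R^3$ along which this is possible. The resulting germs form a connected manifold $\widetilde\Omega\supset\Omega$, locally identified with $\mathbb R^3$, on which $U$ is single valued. It is second countable by the Poincaré–Volterra theorem.

For $p\in\widetilde\Omega$, let $\rho(p)$ be the radius of the largest ball about $p$ to which the germ extends as a family. Let $\rho_k(p)\ge\rho(p)$ be the corresponding radius for the single function $U(\cdot,k)$. By Proposition A.2, $\rho_k=\rho$ for all $k$ outside a polar set $E_0$.

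A $C^2$ surface $\Gamma\subset\widetilde\Omega$, not necessarily closed, is *Neumann at $k$* if $\partial_\nu U(\cdot,k)=0$ on $\Gamma$.

**Theorem 2.1.** *There is a countable set $E\subset(0,\infty)$ such that every surface that is Neumann at some $k_0\in(0,\infty)\setminus E$ is Neumann at every $k\in\mathbb C$.*

The function theory needed for the proof is isolated in the next lemma.

**Lemma 2.2 (Half-plane lemma).** *Let $C>0$, $T=C+1$, and let $A$ be the zero set of a holomorphic function of $(t,k)\in\{\operatorname{Re}t>T\}\times\mathbb C$. Assume that*

- *(a) $\operatorname{Re}(k^2t)\ge(\operatorname{Re}t-C)|k|^2-C$ on $A$;*
- *(b) for each $K$, the set $A$ has no point with $|k|\le K$ and $t$ real and sufficiently large.*

*Then $A$ is empty.*

*Proof.* Put
$$
\phi(t)=\sup\{-\operatorname{Re}(k^2t):(t,k)\in A\},\qquad \sup\emptyset=-\infty .
$$
By (a), $-\operatorname{Re}(k^2t)\le C-|k|^2$ on $A$, so $\phi\le C$. Also $A$ contains no line $\{t\}\times\mathbb C$, since (a) fails for large imaginary $k$.

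Fix $t_1$ and $L>0$. Choose $K$ with $K^2>C+L$ such that no point $(t_1,k)\in A$ has $|k|=K$. For $t$ near $t_1$, the points of $A$ with $|k|<K$ are the roots of a Weierstrass polynomial. The maximum of the pluriharmonic function $-\operatorname{Re}(k^2t)$ over these roots is subharmonic in $t$, and the other points of $A$ contribute less than $-L$. Thus $\max(\phi,-L)$ is subharmonic. Letting $L\to\infty$, we see that $\phi$ is subharmonic or identically $-\infty$.

Now let $K$ be arbitrary. By (a) and (b), the function $\phi+K^2\operatorname{Re}t$ is bounded above on the ray $(T,\infty)$. It is at most $C+K^2\operatorname{Re}t$ everywhere. The Phragmén–Lindelöf principle in each of the two quadrants shows that it is bounded above in the half-plane. It is therefore bounded by its boundary supremum, and
$$
\phi(t)\le C-K^2(\operatorname{Re}t-T).
$$
Letting $K\to\infty$ gives $\phi\equiv-\infty$. ∎

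### 2.1 The total field at complex distance

Take $d=e_3$ and write $x=(y,-t)$, with $y=(y_1,y_2)$. Dot and cross products of complex vectors are bilinear. A real or complex plane $\{n\cdot y=c\}$, $n\ne0$, is called *longitudinal*. Let $\alpha(k)=u_D^\infty(-d,k)$ be the backscattering amplitude. By Proposition A.1 it is meromorphic and not identically zero.

**Proposition 2.3.** *There is $R\ge10$ such that, whenever $k$ is not a pole,*
$$
u(x,k)=e^{-ikt}+e^{ikt}a(y,t,k),
$$
*where $a$ is holomorphic for $|y|<2$ and $R/2<|t|\le\infty$. For some $\beta(k)\in\mathbb C^2$,*
$$
a=\frac{\alpha(k)}{t}+O(t^{-2}),\qquad
\nabla_ya=\frac{ik\,(\alpha(k)y-\beta(k))}{t^2}+O(t^{-3}).\tag{2.1}
$$
*For $\operatorname{Im}k>0$, $|y|\le1$ and $|t|\ge R$,*
$$
|ika+\partial_ta|\le\frac{|k|M(k)}{|t|},\qquad |\nabla_ya|\le\frac{|k|M(k)}{|t|^2},\tag{2.2}
$$
*where $M$ is bounded on bounded subsets of the upper half-plane and*
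$$
M(k)\le \frac{Ce^{C|k|}}{\operatorname{Im}k}.\tag{2.3}
$$

*Proof.* We use the representation (A.1), whose source $g(\cdot,k)$ is supported in a fixed ball. For $z=(z',z_3)$ in this ball, continue $|x-z|$ as
$$
r=(t+z_3)\Big(1+\frac{(y-z')\cdot(y-z')}{(t+z_3)^2}\Big)^{1/2}=t+z_3+O(t^{-1}).
$$
If $R$ is large, $r-t$ is bounded and holomorphic in the stated region, including $t=\infty$. Then
$$
a=\frac1{4\pi}\int\frac{e^{ik(r-t)}}{r}\,g\,dz,\qquad
\nabla_ya=\frac1{4\pi}\int e^{ik(r-t)}\Big(\frac{ik}{r^2}-\frac1{r^3}\Big)(y-z')\,g\,dz .
$$
This gives (2.1), with $4\pi\alpha=\int e^{ikz_3}g\,dz$ and $4\pi\beta=\int z'e^{ikz_3}g\,dz$. It also gives (2.2), with
$$
M(k)=Ce^{C|k|}\,\|g(\cdot,k)\|_{L^2}/|k|.
$$
The two properties of $M$ follow from Proposition A.1(i) and (ii). ∎

### 2.2 Invariant surfaces far from the obstacle

Introduce the vector fields
$$
X=\nabla_xU(x,k),\qquad Y=\nabla_xU(x,-k).
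$$
For real $k$, the function $U(\cdot,-k)$ is a nonzero multiple of $\overline{U(\cdot,k)}$ on $\Omega$, and hence on $\widetilde\Omega$. Both fields are therefore tangent to any surface that is Neumann at a real $k$.

**Proposition 2.4.** *Let $\operatorname{Im}k>0$, and assume that $-k$ is neither a pole of $u$ nor a zero of $\alpha$. Let $|y_0|<1/2$, $\operatorname{Re}t_0>R$ and*
$$
M(k)\,|e^{2ikt_0}|\le\tfrac1{10}\operatorname{Re}t_0.\tag{2.4}
$$
*If $X$ and $Y$ are tangent to a germ $\Sigma$ of a nonsingular complex surface at $(y_0,t_0)$, then $\Sigma$ lies in a longitudinal plane.*

*Proof.* Put $a_\pm=a(\cdot,\cdot,\pm k)$, $\eta=e^{2ikt}$ and $b=\operatorname{Im}k$. In the coordinates $(y,t)$, up to nonzero scalar factors,
$$
X=\big(\eta\nabla_ya_+,\ -ik+\eta(ika_++\partial_ta_+)\big),\qquad
Y=\big(\nabla_ya_-,\ c_-+ik\eta\big),\tag{2.5}
$$
where
$$
c_-=\partial_ta_--ika_-=-\frac{ik\,\alpha(-k)}{t}+O(t^{-2}).
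$$

*Step 1: $\Sigma$ extends to infinity.* Let $t=t_0+s$ with $s\ge0$, and $|y|\le1$. By (2.2) and (2.4), the last component of $X$ in (2.5) has modulus at least $9|k|/10$. The trajectories of $X$ thus solve an equation $dy/dt=V(y,t)$, where
$$
|V|\le\frac{\operatorname{Re}t_0}{9}\,\frac{e^{-2bs}}{(\operatorname{Re}t_0+s)^2}.
$$
A trajectory starting in $|y|<1/2$ exists for all $s\ge0$ and moves by at most $1/9$ in $y$. The holomorphic flow maps $\Phi_s$ converge to a map $\Phi_\infty$, with error $O(|\eta|)$. By Cauchy's estimate, $D_yV$ is integrable along trajectories, so $\Phi_\infty$ has nonzero Jacobian.

The germ $\Sigma$ is the union of the trajectories through the nonsingular curve $\gamma=\Sigma\cap\{t=t_0\}$. Extend $\Sigma$ along these trajectories. By analytic continuation in $t$, the field $Y$ remains tangent to it.

After exchanging $y_1$ and $y_2$ if necessary, $\Phi_\infty(\gamma)$ is a graph $y_2=h(y_1)$ over a small disc. For large $s$, over a slightly smaller disc, the extended surface is a graph
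$$
y_2=h(y_1)+\omega(y_1,t),\qquad \omega=O(|\eta|).
$$
A prime will denote $\partial/\partial y_1$, and we shrink the disc whenever Cauchy's estimate is used. In particular $\omega'=O(|\eta|)$.

*Step 2: the limiting curve is a line.* Put
$$
L=\partial_{y_2}-h'(y_1)\partial_{y_1},\qquad \ell_\pm(y_1,t)=(La_\pm)(y_1,h(y_1),t).
$$
The functions $\ell_\pm$ are holomorphic at $t=\infty$. Tangency of $X$ and of $Y$ gives, respectively,
$$
\partial_t\omega=\frac ik\,\eta\,\ell_++O(|\eta|^2),\tag{2.6}
$$
$$
La_--\omega'\,\partial_{y_1}a_-=(c_-+ik\eta)\,\partial_t\omega\qquad\text{at }y_2=h+\omega.\tag{2.7}
$$
Hence $\ell_-=O(|\eta|)$. A function holomorphic at infinity that decays exponentially along a ray is zero, so $\ell_-\equiv0$.

Write $y^*=\beta(-k)/\alpha(-k)$. By (2.1), the vanishing of the coefficient of $t^{-2}$ in $\ell_-$ reads
$$
h-y_2^*=h'\cdot(y_1-y_1^*).
$$
Differentiating gives $h''=0$.

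*Step 3: $\Sigma$ is the plane over this line.* The first and second $y$-derivatives of $a_-$ are $O(|t|^{-2})$. Since $\alpha(-k)\ne0$, the quantity $|c_-+ik\eta|$ is comparable to $|t|^{-1}$ for large $s$. Therefore (2.7) and $\ell_-\equiv0$ imply
$$
|\partial_t\omega|\le\frac C{|t|}\big(|\omega|+|\omega'|\big).\tag{2.8}
$$

Suppose that $\ell_+\not\equiv0$, and write $\ell_+=\lambda(y_1)t^{-m}+O(t^{-m-1})$ with $\lambda\not\equiv0$. Integrating (2.6) from infinity gives $\omega=O(|\eta||t|^{-m})$, and the same bound holds for $\omega'$. Then (2.8) gives $\partial_t\omega=O(|\eta||t|^{-m-1})$. This contradicts (2.6) wherever $\lambda\ne0$. Thus $\ell_+\equiv0$.

Consequently the affine function $w=y_2-h(y_1)$ satisfies $|dw/ds|\le C|\eta||w|$ along each trajectory in $\Sigma$, for large $s$. Since $|\eta|$ is integrable and $w\to0$, Gronwall's inequality gives $w=0$ for large $s$. By analytic continuation, $w=0$ on $\Sigma$. ∎

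We call a surface *nowhere longitudinal* if no nonempty open subset of it lies in a longitudinal plane.

**Proposition 2.5.** *There is a function $F(x,k)\not\equiv0$, polynomial in the components of $X,Y$ and their $x$-derivatives, such that $F(\cdot,k)$ vanishes on every nowhere longitudinal surface that is Neumann at a real $k$.*

*Proof.* Put $N=X\times Y$. For $k$ as in Proposition 2.4, the cross product of the vectors in (2.5) has two components of the form $\pm ik\,\partial_{y_j}a_-+O(|\eta|)$. Hence $N\not\equiv0$ by (2.1).

On a surface that is Neumann at a real $k$, the fields $X$, $Y$ and $[X,Y]$ are tangent, so $N\cdot[X,Y]=0$. If $N\cdot[X,Y]\not\equiv0$, take this function for $F$.

Otherwise, by the Frobenius theorem, a complex surface tangent to $X$ and $Y$ passes through each point where $N\ne0$. Proposition 2.4 then gives
$$
N\cdot d=0,\qquad N\times(X\cdot\nabla)N=N\times(Y\cdot\nabla)N=0
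$$
on a nonempty open set of $(x,k)$. These identities continue to $\widetilde\Omega\times\mathbb C$. On a Neumann surface, near a point where $N\ne0$, they say that the normal direction is constant and perpendicular to $d$. Hence $N$ vanishes on every nowhere longitudinal Neumann surface. Take for $F$ a component of $N$ that is not identically zero. ∎

### 2.3 Applying Lemma 2.2

For $p\in\widetilde\Omega$, let $\mathcal B_p\subset\mathbb C^3$ be the ball about $p$ of radius $\min(1,\rho(p)/2)$. Also put
$$
\mathcal B_\infty=\{|y|<1/2,\ \operatorname{Re}t>R\}.
$$
We call these convex sets *charts*. By Propositions 2.3 and A.2, the function $U$, and hence $F$, is holomorphic on $\mathcal B\times\mathbb C$ for every chart $\mathcal B$.

Let $Z$ be an irreducible component of $\{F=0\}\subset\mathcal B\times\mathbb C$ on which $k$ is not constant, and let $f$ be a reduced defining function of $Z$. Then
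$$
Z^\circ=Z\cap\{\nabla_xf\ne0\}
$$
is a connected manifold, dense in $Z$, whose slices $k=\text{const}$ are nonsingular surfaces. We say that $Z$ is *moving* if

1. $Xf=Yf=0$ on $Z$;
2. $\partial_kf$ does not vanish identically on $Z$;
3. the slices of $Z^\circ$ are not all locally longitudinal planes.

The negation of condition 3 says that $\partial_tf$ and the Hessian of $f$ restricted to the tangent planes of the slices vanish on $Z^\circ$. Thus each condition asserts or denies an analytic identity on $Z^\circ$, and can be tested on any nonempty open subset. It follows that the union $\mathcal M$ of the moving components is a closed hypersurface, possibly empty, whose definition is consistent on overlaps of neighboring charts.

**Proposition 2.6.** *There are no moving components.*

*Proof.* First work over $\mathcal B_\infty$. On a dense subset of $\mathcal M$, the following hold:

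- the slice is nonsingular, and its germ is not a longitudinal plane;
- $\operatorname{Im}k\ne0$;
- neither $k$ nor $-k$ is a pole of $u$ or a zero of $\alpha$.

At such a point choose $\kappa=\pm k$ with $b=\operatorname{Im}\kappa>0$. Changing the sign of $k$ only exchanges $X$ and $Y$. Hence Proposition 2.4 forces
$$
M(\kappa)\,e^{-2\operatorname{Im}(\kappa t)}>\tfrac1{10}\operatorname{Re}t\ge1.\tag{2.9}
$$
By (2.3), and because $b\le|k|$ and $b\log(1/b)\le1$,
$$
2b\operatorname{Im}(\kappa t)\le b\log M(\kappa)\le C(1+|k|^2).
$$
We may take $C\ge R$. The identity
$$
\operatorname{Re}(\kappa^2t)=|\kappa|^2\operatorname{Re}t-2b\operatorname{Im}(\kappa t)
$$
now gives inequality (a) of Lemma 2.2 on the dense subset, and so on all of $\mathcal M$.

Next consider a point of $\mathcal M$ with $t$ real and $|k|\le K$. Approximate it by points satisfying (2.9). Along them $\liminf\operatorname{Im}(\kappa t)\ge0$, so
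$$
t\le10\sup\{M(\kappa):|\kappa|\le K+1,\ \operatorname{Im}\kappa>0\}<\infty .
$$
This is (b). Apply Lemma 2.2, for each fixed $y$, to a defining function of $\mathcal M$. We conclude that $\mathcal M$ has no points over $\{|y|<1/2,\ \operatorname{Re}t>C+1\}$.

It remains to propagate this conclusion. Suppose that the fibers $\mathcal M_x\subset\mathbb C$ are empty over a nonempty open subset of a chart $\mathcal B$. The set $Q=\{x:\mathcal M_x=\mathbb C\}$ is a proper analytic subset of $\mathcal B$, so $\mathcal B\setminus Q$ is connected.

Given $x_1\notin Q$, choose $k_1\notin\mathcal M_{x_1}$. The complement of $\mathcal M$ is a domain of holomorphy. By Hartogs' theorem [Hör90, Section 2.6], the function
$$
x\mapsto-\log\operatorname{dist}(k_1,\mathcal M_x)
$$
is therefore plurisubharmonic on a ball about $x_1$. If it equals $-\infty$ on a nonempty open subset, it does so on the whole ball. Thus the interior of $\{x:\mathcal M_x=\emptyset\}$ is open and closed in $\mathcal B\setminus Q$, and $\mathcal M\subset Q\times\mathbb C$.

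An irreducible hypersurface contained in $Q\times\mathbb C$ is the product of a component of $Q$ with $\mathbb C$, which violates condition 2. Hence $\mathcal M$ is empty over $\mathcal B$. Since $\widetilde\Omega$ is connected, every chart is reached by a finite chain of overlapping charts. ∎

Put
$$
S=\{p\in\widetilde\Omega:F(p,k)=0\text{ for all }k\}.
$$
This set is closed and has empty interior.

**Proposition 2.7.** *There is a countable set $E_1$ with the following property. If a nowhere longitudinal surface $\Gamma$ is Neumann at some $k_0\in(0,\infty)\setminus E_1$, then $\Gamma\subset S$ and $\Gamma$ is Neumann at every $k$.*

*Proof.* Cover $\widetilde\Omega$ by countably many charts. In each, $\{F=0\}$ has countably many irreducible components $Z$. If $k$ is constant on $Z$, include its value in $E_1$. Otherwise define
$$
A_Z=\begin{cases}Z\cap\{\nabla_xf=0\}&\text{if condition 1 holds},\\ Z\cap\{Xf=Yf=0\}&\text{if it does not}.\end{cases}
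$$
This is a proper analytic subset of $Z$, so its dimension is at most two. Include in $E_1$ every value of $k$ that is constant on some irreducible component of $A_Z$. For all other $k_0$, the slice $A_Z\cap\{k=k_0\}$ has complex dimension at most one, and its real points cannot contain a surface.

By Proposition 2.5, $\Gamma\times\{k_0\}\subset\{F=0\}$. The components are locally finite in number. So for a dense set of points $p\in\Gamma$, a neighborhood of $(p,k_0)$ in $\Gamma\times\{k_0\}$ lies in a single component $Z$, and $(p,k_0)\notin A_Z$.

At such a point $\nabla_xf$ is a nonzero multiple of the normal to $\Gamma$, so $Xf=Yf=0$ there. By the definition of $A_Z$, condition 1 holds for $Z$. Condition 3 holds because the slice contains a piece of $\Gamma$. By Proposition 2.6, condition 2 must fail.

Thus, near $(p,k_0)$, the component $Z$ is the product of a fixed complex surface with a disc in $k$. Consequently $F(p,k)=0$ and $\nu(p)\cdot X(p,k)=0$ for $k$ near $k_0$, and hence for all $k$. Both conclusions extend to $\Gamma$ by continuity. ∎

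### 2.4 Longitudinal planes

Longitudinal Neumann planes do occur: a longitudinal plane of symmetry of $D$ is one. We show that they too persist.

**Proposition 2.8.** *There is a countable set $E_2$ such that every piece of a longitudinal plane in $\widetilde\Omega$ that is Neumann at some $k_0\in(0,\infty)\setminus E_2$ is Neumann at every $k$.*

*Proof.* It suffices to work in one ball $B$ of a countable cover of $\widetilde\Omega$. Let $\mathcal A$ be the set of pairs $(\Pi,k)$ such that $\Pi$ is a real longitudinal plane meeting $B$, $k>0$, and $\Pi\cap B$ is Neumann at $k$. It is a real analytic set, defined by the vanishing of all tangential derivatives of $\partial_\nu U$ at the center of the disc $\Pi\cap B$. It is therefore a countable union of connected analytic submanifolds.

On each of these submanifolds the analytic function $k$ has at most countably many critical values [SS72]. Include them in $E_2$. Through any $(\Pi,k_0)\in\mathcal A$ with $k_0\notin E_2$ there is then an analytic curve $k\mapsto(\Pi_k,k)$ in $\mathcal A$, with $\Pi_{k_0}=\Pi$. If $\Pi_k$ is constant, the conclusion follows by analyticity in $k$. Assume that it is not.

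*Step 1: a reflection identity.* Choose $k_1\notin E_0$, arbitrarily close to $k_0$, at which $d\Pi_k/dk\ne0$. Let $\sigma_k$ be the reflection in $\Pi_k$, and put
$$
\sigma=\sigma_{k_1},\qquad \tau_k=\sigma_k\sigma,\qquad \xi=\frac{d\tau_k}{dk}\Big|_{k=k_1}.
$$
Then $\xi$ is a nonzero Killing field, perpendicular to $d$ and independent of $x_3$. Along $\Pi_{k_1}$ it is normal to $\Pi_{k_1}$.

By uniqueness for the Cauchy problem, $U(\cdot,k)$ is even across $\Pi_k$. Near a point $p_0\in\Pi_{k_1}\cap B$, and for real $k$ near $k_1$, it follows that
$$
U(\sigma x,k)=U(\tau_kx,k).\tag{2.10}
$$
Join $p_0$ by a path to any $q\in\widetilde\Omega$. Being even, $U(\cdot,k_1)$ continues along the reflected path. Since $k_1\notin E_0$, Proposition A.2 lifts that path to $\widetilde\Omega$. Call its endpoint $q^*$.

By analytic continuation, (2.10) holds for $x$ near $q$ and $k$ near $k_1$, with the germ at $q^*$ on the left. In particular $\rho_k(q^*)=\rho_k(\tau_kq)$. We have $\rho_k=\rho$ for a dense set of real $k$, and $\rho$ is continuous. Hence
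$$
\rho(\tau_kq)=\rho(q)\qquad\text{for }k\text{ near }k_1.\tag{2.11}
$$

*Step 2: $\nu\cdot d=0$ at every point of $\partial D$ where $\nu\cdot\xi\ne0$.* Suppose that both quantities are nonzero at $p\in\partial D$. Take $q=p+\delta\nu(p)\in\Omega$, with $\delta>0$ small. The derivative of $\operatorname{dist}(\tau_kq,\partial D)$ at $k_1$ is
$$
\nu(p)\cdot\xi(q)=\nu(p)\cdot\xi(p)\ne0.
$$
Since $\rho\ge\operatorname{dist}(\cdot,\partial D)$ on $\Omega$, equation (2.11) gives $\rho(q)>\delta$. Thus the family $U$ continues from $\Omega$ across $p$. A small piece $\Gamma$ of $\partial D$ about $p$ is then a surface in $\widetilde\Omega$ that is Neumann at every $k$.

Now use (2.10) near $p$. It shows that $\sigma_k\Gamma=\sigma\tau_k^{-1}\Gamma$, regarded as a surface near $p^*$, is Neumann at $k$. This surface is transverse to $d$. By Proposition 2.7 it lies in $S$ when $k\notin E_1$. As $S$ is closed, it does so for all $k$ near $k_1$. But these surfaces sweep out an open set, because $\nu\cdot\xi\ne0$. This is impossible, since $S$ has empty interior.

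*Step 3: $D$ is rotationally symmetric.* By Step 2, $d$ is tangent to $\partial D$ on the relatively open set $O=\{\nu\cdot\xi\ne0\}$. Locally $O$ is therefore a union of segments parallel to $d$, along which $\nu$ and $\xi$ are constant. Since $\nu\cdot\xi$ is constant on such a segment, the whole line containing it remains in $O$. As $\partial D$ is bounded, $O$ is empty.

Thus the flow of $\xi$ preserves $D$. It must consist of the rotations about the line $\Lambda$ through the centroid of $D$ parallel to $d$. Because $\xi$ is normal to $\Pi_{k_1}$, this plane contains $\Lambda$. Letting $k_1\to k_0$ gives $\Lambda\subset\Pi$.

By uniqueness for the scattering problem, $\xi\cdot\nabla U=0$ on $\Omega$ for $k>0$, and hence on $\widetilde\Omega\times\mathbb C$. On $\Pi\setminus\Lambda$ the field $\xi$ is a nonzero normal vector. So $\Pi\cap B$ is Neumann at every $k$. ∎

*Proof of Theorem 2.1.* Let $E$ consist of the positive elements of $E_1\cup E_2$. Given a surface $\Gamma$, let $\Gamma_1$ be the set of points near which it lies in a longitudinal plane. Proposition 2.8 applies to $\Gamma_1$, and Proposition 2.7 applies to $\Gamma\setminus\overline{\Gamma_1}$. Their union is dense in $\Gamma$, so continuity completes the proof. ∎

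### 2.5 Competitors lie inside the obstacle

We need the divergence theorem on a set that may have cusps.

**Lemma 2.9.** *Let $D_1,D_2$ be obstacles whose closures lie in an open ball $B$, and let $W$ be the unbounded component of the intersection of their exteriors. Let $\Xi$ be a vector field, continuous on $\overline W$ and $C^1$ in $W$, with $\operatorname{div}\Xi$ bounded on $W\cap B$. Suppose that $\Xi\cdot\nu_j=0$ on $\partial W\cap\partial D_j$ for $j=1,2$, except possibly where the two boundaries cross transversally. Then*
$$
\int_{W\cap B}\operatorname{div}\Xi\,dx=\int_{\partial B}\Xi\cdot\nu\,dS .
$$

*Proof.* Let $\delta_j$ be the distance to $\partial D_j$. Choose a smooth function $\zeta$ equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Apply the divergence theorem to $\zeta(\delta_1/\varepsilon)\zeta(\delta_2/\varepsilon)\Xi$, extended by zero outside $W$.

In normal coordinates, the terms containing $\zeta'$ are bounded by
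$$
C\sum_{j}\int_{\partial D_j}\ \sup_{0<s<2\varepsilon}\big|(\mathbf 1_W\Xi)(p+s\nu_j(p))\cdot\nu_j(p)\big|\,dS(p).
$$
As $\varepsilon\to0$, the integrand tends to zero except possibly at transversal crossings. These form a curve, which has area zero. Dominated convergence gives the result. ∎

*Proof of Theorem 1.1.* Take $E$ from Theorem 2.1. Let $k\notin E$, and let $D'$ have the same pattern as $D$ at $k$. Let $W$ be the unbounded component of the intersection of their exteriors, where the two total fields agree.

Near any point of $\partial W\cap\Omega$, the exterior side of $\partial D'$ lies in $W$. So $\partial D'$ is Neumann at $k$ there. By Theorem 2.1 it is also Neumann at the imaginary wave number $i$.

Put $v=u(\cdot,i)$. This function is real, analytic and not identically zero, and $\Delta v=v$. The field $\Xi=v\nabla v$ satisfies the hypotheses of Lemma 2.9 for both pairs $(D,D')$ and $(D,D)$; at points where the two boundaries are tangent, their normals agree up to sign. Subtracting the two identities gives
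$$
\int_{\Omega\setminus W}\big(|\nabla v|^2+v^2\big)\,dx=0 .
$$
The open set $D'\cap\Omega\subset\Omega\setminus W$ is therefore empty. Hence $D'\subset\operatorname{int}\overline D=D$. ∎

## 3 Proof of Theorem 1.2

Let $E_3$ be the set of $k\in(0,\infty)\setminus(E\cup E_0)$ at which some obstacle other than $D$ has the same pattern as $D$. It suffices to show that $E_3$ is countable.

For each $k\in E_3$ choose such an obstacle $D_k$. Denote its exterior by $\Omega_k$ and its total field at wave number $k$ by $v_k$. By Theorem 1.1, $D_k\subsetneq D$. Thus $v_k=u(\cdot,k)$ on $\Omega$, and
$$
G_k=D\setminus\overline{D_k}
$$
is a nonempty open set. For $k,m\in E_3$, let $W_{km}\supset\Omega$ be the unbounded component of $\Omega_k\cap\Omega_m$.

**Proposition 3.1.** *If $k,m\in E_3$ and $k\ne m$, then*
$$
\int_{W_{km}\cap D}v_k\overline{v_m}\,dx=0 .
$$

*Proof.* Let $p\in\partial W_{km}\cap\partial D_k\cap\Omega_m$. Join a point of $\Omega$ to $p$ by a path lying in $W_{km}$, except for its endpoint. The whole path lies in $\Omega_m$, so $v_m$ continues $u(\cdot,m)$ along it. Since $m\notin E_0$, Proposition A.2 shows that the family $U$ continues along it too.

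The resulting germ at $p$ equals $\chi(m)v_m$ at wave number $m$. At wave number $k$ it equals $\chi(k)v_k$ on the exterior side of $\partial D_k$. Thus a piece of $\partial D_k$ about $p$ is a surface in $\widetilde\Omega$ that is Neumann at $k$. By Theorem 2.1 it is Neumann at $m$, so the normal derivative of $v_m$ vanishes at $p$.

The same holds with $k$ and $m$ exchanged. Where $\partial D_k$ and $\partial D_m$ are tangent, both normal derivatives vanish by the boundary conditions. Hence
$$
\Xi=\overline{v_m}\,\nabla v_k-v_k\nabla\overline{v_m},\qquad \operatorname{div}\Xi=(m^2-k^2)\,v_k\overline{v_m},
$$
satisfies the hypotheses of Lemma 2.9 for $(D_k,D_m)$. It also satisfies them for $(D,D)$. Subtracting the two identities proves the proposition. ∎

*Proof of Theorem 1.2.* Associate with $k\in E_3$ the pair $(\overline{D_k},\mathbf 1_{G_k}v_k)$. It belongs to a separable metric space, namely the product of the nonempty compact subsets of $\overline D$, with the Hausdorff metric, and $L^2(D)$.

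Suppose that $E_3$ is uncountable. Then there are $k\in E_3$ and a sequence $m_j\in E_3\setminus\{k\}$ such that
$$
\overline{D_{m_j}}\to\overline{D_k},\qquad \mathbf 1_{G_{m_j}}v_{m_j}\to\mathbf 1_{G_k}v_k\ \text{ in }L^2(D).
$$
Each $x\in G_k$ is joined to $\Omega$ by a compact path in $\Omega_k$. For large $j$ this path avoids $\overline{D_{m_j}}$, so $x\in W_{km_j}$. Also $W_{km_j}\cap D\subset G_k\cap G_{m_j}$. Proposition 3.1 and dominated convergence now give
$$
0=\lim_{j\to\infty}\int_{W_{km_j}\cap D}v_k\overline{v_{m_j}}\,dx=\int_{G_k}|v_k|^2\,dx .
$$
This is impossible, since $v_k$ is analytic and not identically zero on the connected set $\Omega_k$.

Thus $E_3$ is countable, and $\widetilde E=(E\cup E_0\cup E_3)\cap(0,\infty)$ is the required polar set. ∎

## Appendix A. Analytic continuation of the total field

This appendix proves the two continuation statements used above, first in the wave number and then in space. Fix $\psi\in C_c^\infty(\mathbb R^3)$ equal to $1$ near $\overline D$, and put $g=[\Delta,\psi]u^s$ and $u^i=e^{ikx\cdot d}$.

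**Proposition A.1.** *The field $u$ is meromorphic in $k\in\mathbb C$, with values in $C^1_{\mathrm{loc}}(\overline\Omega)$, and $u(x,-\bar k)=\overline{u(x,k)}$. Outside the support of $\psi$,*
$$
u^s(x,k)=\int\frac{e^{ik|x-z|}}{4\pi|x-z|}\,g(z,k)\,dz.\tag{A.1}
$$
*Moreover:*

- *(i) there are no poles in $\operatorname{Im}k\ge0$, and $g(\cdot,0)=0$;*
- *(ii) $\|g(\cdot,k)\|_{L^2}\le Ce^{C|k|}/\operatorname{Im}k$ for $\operatorname{Im}k>0$ and $|k|\ge1$;*
- *(iii) $\alpha(i)>0$.*

*Proof.* Seek $u^s$ as a single layer potential with density $\varphi\in C^{0,1/2}(\partial D)$. The boundary condition becomes
$$
\big(-\tfrac12+K_k'\big)\varphi=-ik(\nu\cdot d)\,u^i,
$$
where $K_k'$ is the adjoint double layer operator. It is compact and entire in $k$, and single layer potentials with Hölder densities are $C^1$ up to the boundary [CK83, Chapter 2].

At $k=0$ the operator on the left is injective. Indeed, the potential of a null density vanishes in $\Omega$ by uniqueness for the exterior Neumann problem. It then vanishes in $D$ by the maximum principle, so the density is zero. The analytic Fredholm theorem now gives the meromorphic continuation, with $u^s=O(k)$ at $k=0$. The symmetry under conjugation is inherited from the integral equation.

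We have $(\Delta+k^2)\big((1-\psi)u^s\big)=-g$. This yields (A.1) for $\operatorname{Im}k>0$, and then everywhere by continuation. Suppose there were a pole $k_0\ne0$ with $\operatorname{Im}k_0\ge0$. Its leading Laurent coefficient would solve the homogeneous Neumann problem, and by (A.1) it would be radiating. It would therefore vanish. This proves (i).

For (ii), let $b=\operatorname{Im}k$. The function $w=u^s+\psi u^i$ lies in the domain of the Neumann Laplacian on $\Omega$, and
$$
(\Delta+k^2)w=f:=[\Delta,\psi]u^i,\qquad \|f\|_{L^2}\le Ce^{C|k|}.
$$
For real $s$ we have $|k^2-s^2|=|k-s||k+s|\ge|k|b$. Therefore
$$
\|w\|\le\frac{\|f\|}{|k|b},\qquad
\|\nabla w\|^2\le|k|^2\|w\|^2+\|f\|\|w\|\le\frac{2\|f\|^2}{b^2}.
$$
Since $g=[\Delta,\psi](w-\psi u^i)$ and $b\le|k|$, this gives (ii).

Finally, Green's representation gives $4\pi\alpha(k)=\int_{\partial D}u\,\partial_\nu u^i\,dS$. At $k=i$ both $u^i$ and $u^s$ are real, and $\partial_\nu u^i=-\partial_\nu u^s$ on $\partial D$. Hence
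$$
4\pi\alpha(i)=\int_D\big(|\nabla u^i|^2+|u^i|^2\big)\,dx+\int_\Omega\big(|\nabla u^s|^2+|u^s|^2\big)\,dx>0 .
$$
This is (iii). ∎

The next proposition adapts the classical Hartogs–Lelong argument on radii of convergence that depend on a parameter.

**Proposition A.2.** *A family on a real ball of radius $r$ extends holomorphically to the concentric complex ball of radius $r/2$, times $\mathbb C$. There is a Borel polar set $E_0\subset\mathbb C$ such that, for $k\notin E_0$:*

- *(i) $\rho_k=\rho$ on $\widetilde\Omega$;*
- *(ii) if the germ of $U(\cdot,k)$ at $p\in\widetilde\Omega$ continues analytically along a path in $\mathbb R^3$, then that path lifts to $\widetilde\Omega$ starting from $p$.*

*Proof.* Place the center at the origin, and use Green's representation on the sphere $|z|=0.9r$. For complex $x$ with $|x|<r/2$, we have $|\operatorname{Re}x|+|\operatorname{Im}x|<0.9r$. Thus $(x-z)\cdot(x-z)$ has positive real part, and the kernel is holomorphic in $(x,k)$. This proves the first assertion.

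Now take $p\in\widetilde\Omega$ as origin. Expansion in spherical harmonics gives
$$
U(x,k)=\sum_{l\ge0}P_l(x,k)\,\mathcal J_l(k|x|),\qquad \mathcal J_l(z)=(2l+1)!!\,z^{-l}j_l(z).
$$
Here $j_l$ is the spherical Bessel function, and $P_l$ is a homogeneous harmonic polynomial of degree $l$ whose coefficients are entire in $k$. Since $\mathcal J_l\to1$ locally uniformly,
$$
-\log\rho_k(p)=v(k):=\limsup_{l\to\infty}\frac1l\log\|P_l(\cdot,k)\|_{L^2(S^2)} .
$$

The functions under the upper limit are subharmonic and locally uniformly bounded above. By the Brelot–Cartan theorem [Ran95, Section 3.4], the upper regularization $v^*$ is subharmonic or identically $-\infty$, and $v=v^*$ outside a Borel polar set. Since $v^*\le-\log\rho(p)$ on all of $\mathbb C$, Liouville's theorem shows that $v^*$ is a constant $c\ge-\infty$.

By Hartogs' lemma, the series then converges locally uniformly on $\{|x|<e^{-c}\}\times\mathbb C$. Hence $\rho(p)\ge e^{-c}$, and so $\rho_k(p)=\rho(p)$ outside the polar set.

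Let $E_0$ be the union of these polar sets over a countable dense set of points $p$. Each of $\rho$ and $\rho_k$ is locally $1$-Lipschitz on $\widetilde\Omega$, or identically infinite. This proves (i).

For (ii), the radii of the continued germs of $U(\cdot,k)$ have a positive lower bound along the compact path. By (i), the same bound holds for $\rho$ on any part of the path that has been lifted. The lift therefore extends to the whole path. ∎
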